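# A non-commutative IP Szemerédi theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove multiple recurrence for any number of commuting measure-preserving actions of an arbitrary group, with no amenability assumption. The set of return times is IP\*, and boundedly many of its translates cover the group. The constants depend only on the number of actions and the measure of the set. This answers questions of Austin and of Jamneshan and Pan. The result follows from a recurrence theorem that assumes only a triangular family of commutation relations, and that also contains the IP Szemerédi and density Hales–Jewett theorems.

## 1. Introduction

Let $T_1,\dots,T_d$ be measure-preserving actions of a group $G$ on a probability space $(X,\mu)$. Assume that they commute, meaning $T_i^gT_j^h=T_j^hT_i^g$ for $i\ne j$. For a set $A$ of positive measure, put
$$
R_c(A)=\Big\{g\in G:\ \mu\Big(A\cap\bigcap_{k=1}^d (T_k^g\cdots T_1^g)^{-1}A\Big)\ge c\Big\}.
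$$
The multiple recurrence problem asks whether $R_c(A)$ is large for some $c>0$. For $G=\mathbb Z$ this is the multidimensional Szemerédi theorem of Furstenberg and Katznelson [FK1], which Austin [A1] reproved using extensions and an infinitary removal lemma.

A subset of $G$ is *syndetic* if finitely many of its translates cover $G$. It is $\mathrm{IP}_r^*$ if, for all $g_1,\dots,g_r\in G$, it contains a product $g_{h_1}\cdots g_{h_n}$ with $n\ge1$ and $h_1<\dots<h_n$. The same condition for infinite sequences defines $\mathrm{IP}^*$. A set is *central\** if it belongs to every minimal idempotent ultrafilter on $G$. These notions satisfy
$$\mathrm{IP}_r^*\ \Longrightarrow\ \mathrm{IP}^*\ \Longrightarrow\ \text{central}^*\ \Longrightarrow\ \text{syndetic}.$$

### Previous results

* For abelian groups, Furstenberg and Katznelson [FK2] proved that the return set is $\mathrm{IP}^*$. This is the IP Szemerédi theorem. McCutcheon [Mc] proved a "half-commutative" version of its double recurrence case.
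* For countable amenable groups, syndeticity is due to Bergelson, McCutcheon and Zhang [BMZ] for $d=2$, and to Austin [A3] for all $d$.
* For arbitrary countable groups, Bergelson and McCutcheon [BM] proved that the return set is central\* when $d=2$.
* Jamneshan and Pan [JP] obtained syndeticity with constants that are uniform over any uniformly amenable class of groups, such as the solvable groups of a given derived length.

Austin [A3, §1] asked whether the theorem of [BM] can be extended to more actions. Jamneshan and Pan [JP, §1] record this as open. They also ask whether their constants can be made uniform over all amenable groups, and raise the possibility of uniformity over all groups.

### New results

**Theorem A.** For every $d\ge1$ and $\delta>0$ there are $r\in\mathbb N$ and $c>0$ with the following property. Let $G$ be any group, let $T_1,\dots,T_d$ be commuting measure-preserving actions of $G$, and let $\mu(A)\ge\delta$. Then $R_c(A)$ is $\mathrm{IP}_r^*$. Moreover, $G$ is covered by at most $2^{r-1}$ left translates of $R_c(A)$, and by at most $2^{r-1}$ right translates.

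This answers the questions above. To my knowledge, the $\mathrm{IP}^*$ conclusion for general groups is new even for $d=2$.

We deduce Theorem A from a stronger statement. Call a family $(T_{k,h})_{1\le k\le d,\ 1\le h\le r}$ of invertible measure-preserving transformations **triangular** if
$$
T_{l,g}T_{k,h}=T_{k,h}T_{l,g}\qquad\text{whenever } l<k\text{ and }g<h.
$$
No other commutation is required. For $\alpha=\{h_1<\dots<h_n\}$, write $T_{k,\alpha}=T_{k,h_1}\cdots T_{k,h_n}$.

**Theorem B.** For every $d\ge1$ and $\delta>0$ there are $r\in\mathbb N$ and $c>0$ such that, for every triangular family $(T_{k,h})_{k\le d,\,h\le r}$ and every $A$ with $\mu(A)\ge\delta$, some nonempty $\alpha\subseteq\{1,\dots,r\}$ satisfies
$$
\mu\Big(A\cap\bigcap_{k=1}^d(T_{k,\alpha}\cdots T_{1,\alpha})^{-1}A\Big)\ge c .
$$
This remains true if $\mu$ is only finitely additive.

**Corollary C.** Let $G$ be an amenable group, for example a finite group, and let $\mathfrak m$ be a left-invariant mean on $G^d$. Let $r,c$ be as in Theorem B. If $\mathfrak m(E)\ge\delta$ and $g_1,\dots,g_r\in G$, then there is a nonempty increasing product $g=g_{h_1}\cdots g_{h_n}$ such that
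$$
(x_1,x_2,\dots,x_d),\ (gx_1,x_2,\dots,x_d),\ \dots,\ (gx_1,gx_2,\dots,gx_d)\in E
$$
for a set of $(x_1,\dots,x_d)$ of mean at least $c$.

Theorem B also gives the density Hales–Jewett theorem [FK3] in a few lines (§7). The proof uses compactness and yields no explicit values of $r$ and $c$.

### Method

We follow the strategy of [A1]: enlarge the system until certain $\sigma$-algebras become conditionally independent, then apply a version of Tao's infinitary removal lemma [Tao]. Line laws and insensitive $\sigma$-algebras are adapted from [FK3, A2]. Sated extensions and relative co-induction are due to Austin [A2, A3].

The new step is the construction of the extensions (Proposition 4). We do not try to preserve full commutativity. Triangular families are the actions of a right-angled Artin group, whose relevant subgroups split as iterated amalgamated products. These splittings let us turn the partial symmetries of an IP-limit into actual transformations. Thus the generality of Theorem B is used even in the proof of Theorem A.

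## 2. Triangular groups and line laws

Fix $d$ and put $V=\{0,\dots,d\}$. Functions are real-valued, and identities between measurable objects hold almost everywhere.

### The groups

Let $I$ be a countable linearly ordered set, whose elements we call *letters*. Let $\Gamma(I)$ be the group with generators $s_k^h$ ($k\in V$, $h\in I$) and the following relations. First, $s_0^h=1$. Second, writing $t_{ik}^h=s_k^h(s_i^h)^{-1}$,
$$
s_l^g\ \text{ commutes with }\ t_{ik}^h\qquad\text{if } g<h\text{ and } l\le\min(i,k). \tag{1}
$$
The superscripts are labels, not powers.

For a finite set $\alpha=\{h_1<\dots<h_n\}$, put $s_k^\alpha=s_k^{h_1}\cdots s_k^{h_n}$ and $t_{ik}^\alpha=s_k^\alpha(s_i^\alpha)^{-1}$. Empty products equal $1$. Then
$$
t_{ik}^\alpha=t_{jk}^\alpha t_{ij}^\alpha\quad\text{for all }i,j,k,
\qquad\qquad
t_{ik}^\alpha=t_{ik}^{h_1}\cdots t_{ik}^{h_n}\quad\text{for } i\le k. \tag{2}
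$$
The second identity follows by induction: if $h<\min\beta$, then (1) gives
$$t_{ik}^{\{h\}\cup\beta}=s_k^h\,t_{ik}^\beta\,(s_i^h)^{-1}=t_{ik}^ht_{ik}^\beta .$$

A *block sequence* is a family $(\alpha_h)_{h\in I'}$ of nonempty finite subsets of $I$ with $\max\alpha_g<\min\alpha_h$ whenever $g<h$. By (1) and (2), the rule $s_k^h\mapsto s_k^{\alpha_h}$ defines a homomorphism $\Gamma(I')\to\Gamma(I)$. We call it a *substitution*. Composites of substitutions are substitutions. If $I'\subseteq I$, the natural map $\Gamma(I')\to\Gamma(I)$ is injective, because deleting the other letters gives a left inverse.

**Lemma 1.** Let $V'=\{0=b_0<b_1<\dots<b_n\}\subseteq V$, and put $a_p^h=t^h_{b_{p-1}b_p}$ for $1\le p\le n$. The subgroup generated by any subset of the elements $a_p^h$ is presented by those relations
$$
a_p^ga_q^h=a_q^ha_p^g\qquad(p<q,\ g<h) \tag{3}
$$
that involve only members of that subset.

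*Proof.* Define $\Gamma'$ in the same way as $\Gamma(I)$, with $V'$ in place of $V$. In $\Gamma'$ we have $t^h_{b_pb_q}=a_q^h\cdots a_{p+1}^h$ for $p<q$, and in particular $s^h_{b_q}=a_q^h\cdots a_1^h$. Under this change of generators, (1) is equivalent to (3).

The monotone map $k\mapsto\max\{b\in V':b\le k\}$ preserves the relations (1). It therefore induces a left inverse to the natural map $\Gamma'\to\Gamma(I)$. This proves the lemma for the full set of generators. For a subset, sending the other generators to $1$ preserves (3) and again gives a left inverse. ∎

Taking $V'=V$ shows that triangular families indexed by $I$ are exactly the measure-preserving actions of $\Gamma(I)$, with $t_{k-1,k}^h$ acting as $T_{k,h}$. By (2), $s_k^\alpha$ then acts as $T_{k,\alpha}\cdots T_{1,\alpha}$.

### Processes

Let $\Omega$ be a compact metric space. A countable group $\Gamma$ acts on $\Omega^\Gamma$ by $(\gamma u)(\gamma')=u(\gamma'\gamma)$. A *process* on $\Gamma$ is a random element $u\in\Omega^\Gamma$ whose law is invariant under this action.

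Write $[n]=\{1,\dots,n\}$. For infinite $I$, call a process $u$ on $\Gamma(I)$ *homogeneous* if, for each $n$, the law $P_n$ of $u\circ\sigma$ is the same for all substitutions $\sigma:\Gamma([n])\to\Gamma(I)$. In that case the law $\lambda$ of
$$\big(u(s_0^\alpha),\dots,u(s_d^\alpha)\big)\in\Omega^V$$
does not depend on the nonempty set $\alpha$. Any measure $\lambda$ arising in this way is called a **line law**. Its coordinate marginals are equal, and we denote them by $\mu$.

The laws $P_n$ are consistent under substitutions. Conversely, by Kolmogorov's theorem, any consistent sequence of invariant laws $P_n$ defines a homogeneous process on $\Gamma(I)$ for every countably infinite $I$. So a line law can be realized on whichever $I$ is convenient.

**Lemma 2.** For every process $u$ on $\Gamma(\mathbb N)$, some line law is a weak limit of laws of $(u(s_k^\alpha))_{k\in V}$ with $\alpha\neq\emptyset$.

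*Proof.* The Milliken–Taylor theorem [Mi, Tay] states the following. Given an infinite block sequence in $\mathbb N$ and a finite colouring of the $n$-term block sequences, there is an infinite block sequence, made of finite unions of the given blocks, such that all $n$-term block sequences made of finite unions of its blocks have the same colour.

The space of laws on $\Omega^{\Gamma([n])}$ is compact and metrizable. Applying the theorem repeatedly gives infinite block sequences $\beta^{(1)},\beta^{(2)},\dots$, each made from the previous one, with the following property. For $n\le q$, the laws of $u\circ\sigma$, where $\sigma$ ranges over the $n$-term substitutions made from $\beta^{(q)}$, form a set of diameter at most $1/q$.

For fixed $n$ these sets are nested, so their closures shrink to a single invariant law $P_n$. The $P_n$ are consistent, because a composite of substitutions is a substitution. The resulting homogeneous process has the required line law. ∎

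For a line law $\lambda$ and a nonempty $e\subseteq V$, let $\Phi_e$ be the $\sigma$-algebra of Borel sets $B\subseteq\Omega$ such that
$$1_B(x_i)=1_B(x_j)\quad\text{for $\lambda$-almost every $x$ and all } i,j\in e.$$
Thus $\Phi_{\{i\}}$ is the whole Borel $\sigma$-algebra, and $\Phi_{e'}\subseteq\Phi_e$ when $e\subseteq e'$.

An *extension* of $(\Omega,\lambda)$ is a line law $(\Omega\times K,\lambda')$, with $K$ compact metric, that projects to $\lambda$. We regard functions on $\Omega$ as functions on $\Omega\times K$ and use primes for objects attached to the extension. Then $\Phi_e\subseteq\Phi'_e$.

## 3. Amalgamating actions

For a countable group $P$, a *$P$-system* is a standard probability space with a measure-preserving action of $P$. A *$P$-map* is a measure-preserving $P$-equivariant map. We use the following result.

**Relative co-induction** (Austin [A3, Theorem 2.1]). Let $C\le P$ be countable groups, let $X$ be a $P$-system, let $Y$ be a $C$-system, and let $Y\to X$ be a $C$-map. Then there are a $P$-system $X'$ and a $C$-map $X'\to Y$ such that the composite $X'\to X$ is a $P$-map.

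**Lemma 3.** Let $P$ and $M$ be countable groups with a common subgroup $C$. Let $X$ be a $P$-system, $Y$ an $M$-system, and $Y\to X$ a $C$-map. Then there is a standard probability space $U$ with measure-preserving actions of $P$ and $M$ that agree on $C$, together with an $M$-map $U\to Y$ whose composite $U\to X$ is a $P$-map.

*Proof.* Put $Y_0=X$ and $Y_1=Y$. Apply relative co-induction alternately to $C\le P$ and $C\le M$. This gives a tower of $C$-maps $Y_{n+1}\to Y_n$ in which $Y_{n+2}\to Y_n$ is a $P$-map for even $n$ and an $M$-map for odd $n$. Let $U$ be the inverse limit. The even levels give it an action of $P$ and the odd levels give it an action of $M$. Both restrict to the inverse limit action of $C$. ∎

## 4. The extension theorem

**Proposition 4.** Let $(\Omega,\lambda)$ be a line law, let $D\subseteq V$, and let $m\in V$. For $0\le k\le m$, let $f_k$ be bounded and $\Phi_{D\cup\{k\}}$-measurable. Then there are an extension $(\Omega',\lambda')$ and bounded functions $\varphi_0,\dots,\varphi_{m-1}$ on $\Omega'$ such that:

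1. each $\varphi_k$ is $\Phi'_{D\cup\{k,m\}}$-measurable;
2. the law of $(\varphi_0,\dots,\varphi_{m-1},f_m)$ under $\mu'$ equals the law of $(f_0(x_0),\dots,f_m(x_m))$ under $\lambda$.

*Proof.* We may assume $|f_k|\le1$. Realize $\lambda$ by a homogeneous process $u$ on $\Gamma(\mathbb Q\cup\{\infty\})$, where $\infty$ is the largest letter, and put $\Gamma=\Gamma(\mathbb Q)$.

For $b\in D\cup\{k\}$ we have $f_k(u(s_b^h))=f_k(u(s_k^h))$. Translating on the right by $(s_k^h)^{-1}\gamma$ gives
$$
f_k(u(t_{kb}^h\gamma))=f_k(u(\gamma))\qquad(b\in D\cup\{k\},\ h\in\mathbb Q,\ \gamma\in\Gamma). \tag{4}
$$
We will adjoin $\varphi_{m-1},\dots,\varphi_0$ one at a time, each as an entire process on $\Gamma$.

**Step 1: the arrays to be reproduced.** Let $\Lambda_j\le\Gamma$ be generated by the $s_l^h$ with $l\le j$. For $j\le k\le m$, put
$$
\Theta_{jk}=\{t_{jk}^\alpha\eta:\ \alpha\subset\mathbb Q\text{ finite, possibly empty},\ \eta\in\Lambda_j\}.
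$$
Define $\Lambda_j^{<h}$ and $\Theta_{jk}^{<h}$ in the same way, using only letters less than $h$. Then $\Theta_{jj}=\Lambda_j$. For $k>j$, the identity $t_{jk}^\alpha=t_{j+1,k}^\alpha t_{j,j+1}^\alpha$ gives
$$\Theta_{jk}\subseteq\Theta_{j+1,k}. \tag{5}$$
For $\gamma=t_{jk}^\alpha\eta\in\Theta_{jk}^{<h}$, (1) and (2) give
$$\gamma\, t_{jk}^h=t_{jk}^{\alpha\cup\{h\}}\eta\in\Theta_{jk}. \tag{6}$$

Set $F_k(\gamma)=f_k(u(\gamma s_k^\infty))$. For fixed $j$, the array $(F_k|_{\Theta_{jk}})_{j\le k\le m}$ has three symmetries.

* **(S1)** Its law is invariant under simultaneous right translation by $\Lambda_j$.
* **(S2)** Its law is invariant under order automorphisms of $\mathbb Q$, acting on letters.
* **(S3)** For each $h\in\mathbb Q$, the arrays $(F_k(\gamma t_{jk}^h))$ and $(F_k(\gamma))$, indexed by $j\le k\le m$ and $\gamma\in\Theta_{jk}^{<h}$, have the same law.

To see this, note that (1) and (2) give $t_{jk}^\alpha\eta s_k^\infty=t_{jk}^{\alpha\cup\{\infty\}}\eta s_j^\infty$. Removing the common right factor $s_j^\infty$, we find that $(F_k(t_{jk}^\alpha\eta))_{k,\alpha,\eta}$ has the same law as
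$$\Big(f_k\big(u(t_{jk}^{\alpha\cup\{\infty\}}\eta)\big)\Big)_{k,\alpha,\eta}.$$
Now (S1) follows from the invariance of $u$, and (S2) from its homogeneity. For (S3), use (6) and the substitution that fixes the letters below $h$ and sends $\infty$ to $\{h,\infty\}$.

**Step 2: the induction statement.** For $j=m,m-1,\dots,0$ we construct a process $(v,\varphi_j,\dots,\varphi_m)$ on $\Gamma$, with values in $\Omega\times[-1,1]^{m-j+1}$, satisfying the following.

* **(H1)** $v$ has the law of $u|_\Gamma$, and $\varphi_m=f_m\circ v$.
* **(H2)** $\varphi_k(t_{kb}^h\gamma)=\varphi_k(\gamma)$ for $j\le k\le m$, $b\in D\cup\{m\}$, $h\in\mathbb Q$ and $\gamma\in\Gamma$.
* **(H3)** $(\varphi_k|_{\Theta_{jk}})_{j\le k\le m}$ has the same law as $(F_k|_{\Theta_{jk}})_{j\le k\le m}$.

By (2), property (H2) implies the same identity with $t_{kb}^\alpha$ in place of $t_{kb}^h$.

For $j=m$, take $v=u|_\Gamma$ and $\varphi_m=f_m\circ v$. Then (H2) is (4), and (H3) follows from invariance.

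Suppose that the process has been constructed for $j+1$, and let $Z$ be its path space, which is a $\Gamma$-system. For $z=(v,\varphi_{j+1},\dots,\varphi_m)\in Z$, put
$$q(z)=(\varphi_k|_{\Theta_{jk}})_{j<k\le m},\qquad\text{and let}\qquad \mathbf F=(F_k|_{\Theta_{jk}})_{j<k\le m}.$$
By (5) and (H3), $q(z)$ has the law of $\mathbf F$.

Let $\kappa_{\mathbf F}$ be the conditional law of $F_j|_{\Lambda_j}$ given $\mathbf F$. Define a measure on
$$W=Z\times[-1,1]^{\Lambda_j}$$
by choosing $z\in Z$ and then choosing $w$ with law $\kappa_{q(z)}$. By (S1) the kernel $\kappa$ is $\Lambda_j$-equivariant, and so is $q$. Hence $W$ is a $\Lambda_j$-system. By construction,
$$
(w,q(z))\ \text{ has the same law as }\ (F_j|_{\Lambda_j},\mathbf F). \tag{7}
$$

**Step 3: partial symmetries of $W$.** Put $V_+=\{b\in D\cup\{m\}:b>j\}$.

*Claim.* For $b\in V_+$ and $h\in\mathbb Q$, the conditional law of $w|_{\Lambda_j^{<h}}$ given $z$ is unchanged when $z$ is replaced by $t_{jb}^hz$.

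Let $\xi$ be a continuous function of finitely many of the variables $F_j(\eta)$ with $\eta\in\Lambda_j^{<h}$. Write $\mathbb E(\xi\mid\mathbf F)=\psi(\mathbf F)$. It suffices to show that $\psi(q(t_{jb}^hz))=\psi(q(z))$.

First, $\psi$ may be taken to depend only on coordinates in the sets $\Theta_{jk}^{<h}$. Indeed, let $\psi'$ be a bounded function of finitely many coordinates of $\mathbf F$. Some order automorphism of $\mathbb Q$ fixes the finitely many letters used by $\xi$ and moves all the letters used by $\psi'$ below $h$. By (S2), this does not change $\|\xi-\psi'(\mathbf F)\|_2$. So the coordinates in the sets $\Theta_{jk}^{<h}$ approximate $\xi$ in $L^2$ as well as all the coordinates do. The assertion follows from uniqueness of the orthogonal projection.

Next, put
$$\tau\mathbf F=\big(F_k(\gamma t_{jk}^h)\big)_{j<k\le m,\ \gamma\in\Theta_{jk}^{<h}},$$
which is a function of $\mathbf F$ by (6). Since $t_{jj}^h=1$, (S3) gives
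$$\|\xi-\psi(\tau\mathbf F)\|_2=\|\xi-\psi(\mathbf F)\|_2 .$$
Uniqueness of the projection now gives $\psi(\tau\mathbf F)=\psi(\mathbf F)$.

Finally, let $k>j$. Since $t_{jb}^\beta=t_{kb}^\beta t_{jk}^\beta$, property (H2) gives $\varphi_k(t_{jb}^\beta\gamma')=\varphi_k(t_{jk}^\beta\gamma')$ for all finite $\beta$ and all $\gamma'\in\Gamma$. So for $\gamma=t_{jk}^\alpha\eta\in\Theta_{jk}^{<h}$,
$$
\varphi_k(\gamma t_{jb}^h)
=\varphi_k(t_{jk}^\alpha t_{jb}^h\eta)
=\varphi_k(t_{jb}^{\alpha\cup\{h\}}\eta)
=\varphi_k(t_{jk}^{\alpha\cup\{h\}}\eta)
=\varphi_k(\gamma t_{jk}^h).
$$
Thus $q(t_{jb}^hz)$ agrees with $\tau q(z)$ on the coordinates used by $\psi$. Hence $\psi(q(t_{jb}^hz))=\psi(\tau q(z))=\psi(q(z))$, which proves the claim.

**Step 4: making the partial symmetries global.** Apply Lemma 1 with $V'=\{0,\dots,j\}\cup V_+$. Call $a_p^h$ *low* if $p\le j$ and *high* otherwise. The low generators generate $\Lambda_j$. The high generators with letter $h$ generate the same group as the elements $t_{jb}^h$ with $b\in V_+$.

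Fix a finite set $H=\{h_1<\dots<h_N\}\subset\mathbb Q$. Let $K_n$ be generated by the high generators with letters $h_n,\dots,h_N$, and let $K_{N+1}=\{1\}$. Put
$$
L_n=\Lambda_j^{<h_n},\qquad P_n=L_n\times K_n,\qquad C_n=L_n\times K_{n+1},\qquad M_n=\langle\Lambda_j,K_n\rangle .
$$
All of these are subgroups of $\Gamma$, and the products are direct by Lemma 1. Moreover,
$$
M_n=P_n*_{C_n}M_{n+1}. \tag{8}
$$
Indeed, the generators of $M_n$ outside $M_{n+1}$ are the high generators with letter $h_n$. Within $M_n$, a relation (3) pairs such a generator either with a low generator having an earlier letter, or with a high generator having a later letter. Both kinds lie in $P_n$, so (8) follows from Lemma 1.

Let $W_n=Z\times[-1,1]^{L_n}$, with the measure projected from $W$. Let $L_n$ act on both coordinates, and let $K_n$ act on $Z$ only. By the claim, $W_n$ is a $P_n$-system. For $n<N$, the projection $W_{n+1}\to W_n$ is a $C_n$-map.

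We construct, for $n=N+1,N,\dots,1$, an $M_n$-system $U_n$ and a $\Lambda_j$-map $U_n\to W$ such that
$$
\text{the composite } U_n\to W_{n'}\text{ is a $P_{n'}$-map whenever } n\le n'\le N. \tag{9}
$$
Start with $U_{N+1}=W$. Given $U_{n+1}$, the composite $U_{n+1}\to W_n$ is a $C_n$-map. For $n=N$ this holds because $C_N\le\Lambda_j$. For $n<N$ it holds because the map factors through $W_{n+1}$ and $C_n\le P_{n+1}$.

Apply Lemma 3 to this map. We obtain a space $U_n$ with actions of $P_n$ and $M_{n+1}$ that agree on $C_n$, and by (8) they define an action of $M_n$. The map $U_n\to U_{n+1}$ is an $M_{n+1}$-map, and $U_n\to W_n$ is a $P_n$-map. Since $P_{n'}\le M_{n+1}$ for $n'>n$, (9) holds.

The map $U_1\to Z$ is equivariant for both $\Lambda_j$ and $K_1$, so it is an $M_1$-map. By (9) with $n'=1$, the coordinate $w(1)$, viewed as a function on $U_1$, is $K_1$-invariant.

Apply relative co-induction to $M_1\le\Gamma$. It gives a $\Gamma$-system $Z'$ and an $M_1$-map $Z'\to U_1$ such that $Z'\to Z$ is a $\Gamma$-map. For $z'\in Z'$, let $z$ be its image in $Z$, and let $\varphi_j(\gamma)$ be the value of $w(1)$ at the image of $\gamma z'$ in $U_1$. Then $(z,\varphi_j)$ is a process on $\Gamma$ such that:

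* $(z,\varphi_j|_{\Lambda_j})$ is distributed according to the measure on $W$;
* $\varphi_j(t_{jb}^h\gamma)=\varphi_j(\gamma)$ for $b\in V_+$, $h\in H$ and $\gamma\in\Gamma$.

Let $H$ increase to $\mathbb Q$ and take a weak subsequential limit of these processes. Both properties persist, the second now for all $h\in\mathbb Q$.

The law of $z$ is unchanged, so (H1) holds, as does (H2) for $k>j$. Property (H3) follows from (7). It remains to check (H2) for $k=j$ and $b\in D$ with $b\le j$. In that case $t_{jb}^h\in\Lambda_j$, and $\varphi_j|_{\Lambda_j}$ has the law of $(f_j\circ u)|_{\Lambda_j}$. So (4) gives $\varphi_j(t_{jb}^h)=\varphi_j(1)$, and right translation gives (H2). This completes the induction.

**Step 5: conclusion.** Take the process for $j=0$. Restrict $(v,\varphi_0,\dots,\varphi_{m-1})$ to $\Gamma(\mathbb N)$ and apply Lemma 2. This gives a line law $\lambda'$ on $\Omega'=\Omega\times[-1,1]^m$, which extends $\lambda$ by (H1). Denote the new coordinate functions again by $\varphi_k$.

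By (H2), for every $\alpha$ and every $b\in D\cup\{m\}$,
$$\varphi_k(s_b^\alpha)=\varphi_k(t_{kb}^\alpha s_k^\alpha)=\varphi_k(s_k^\alpha).$$
These closed conditions pass to $\lambda'$, which proves assertion 1.

The measure $\mu'$ is the law of the process at the identity. Since $1\in\Theta_{0k}$ for every $k$, (H3) shows that $(\varphi_k(1))_{k\le m}$ has the law of $(f_k(u(s_k^\infty)))_{k\le m}$. Together with (H1), this proves assertion 2. ∎

## 5. Sated line laws

For a family $\mathcal E$ of nonempty subsets of $V$, put $\Phi_{\mathcal E}=\bigvee_{e\in\mathcal E}\Phi_e$. An empty join is the trivial $\sigma$-algebra. Call a line law **sated** if
$$\mathbb E(f\mid\Phi'_{\mathcal E})=\mathbb E(f\mid\Phi_{\mathcal E})$$
for every extension, every $\mathcal E$ and every $f\in L^2(\mu)$.

**Lemma 5.** Every line law has a sated extension.

*Proof.* This is Austin's energy increment argument.

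First consider a tower of extensions $\lambda_n$ on $\Omega_n=\Omega\times K_1\times\dots\times K_n$. Its inverse limit is a line law. To see this, realize each $\lambda_n$ by a homogeneous process on $\Gamma(\mathbb N)$, fill the remaining coordinates of $\Omega\times\prod_iK_i$ with constants, and take a weak subsequential limit. Invariance and homogeneity pass to the limit.

Now build such a tower recursively, choosing a countable dense subset of $L^2(\mu_n)$ at each stage. Arrange that every pair $(f,\mathcal E)$, with $f$ in one of these sets, is treated at infinitely many steps. When $(f,\mathcal E)$ is treated at step $n$, choose $\lambda_{n+1}$ so that $\|\mathbb E(f\mid\Phi_{\mathcal E})\|_2$ is within $1/n$ of its supremum over all extensions of $\lambda_n$.

This norm never decreases under extension, and every extension of the inverse limit extends each $\lambda_n$. So no extension of the inverse limit increases the norm for any treated pair. By Pythagoras's theorem, the conditional expectation itself is unchanged. The treated functions are dense in $L^2$ of the inverse limit, which is therefore sated. ∎

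For the rest of this section, $\lambda$ is sated.

**Lemma 6.** Let $D\subseteq V$, $m\in V$ and $J\subseteq\{0,\dots,m-1\}$. Let $f_k\in L^\infty(\Phi_{D\cup\{k\}})$ for $k\in J\cup\{m\}$. Then
$$\int f_m(x_m)\prod_{k\in J}f_k(x_k)\,d\lambda$$
is unchanged when $f_m$ is replaced by its conditional expectation on $\bigvee_{k\in J}\Phi_{D\cup\{k,m\}}$.

*Proof.* That conditional expectation is $\Phi_{D\cup\{m\}}$-measurable. Subtracting it from $f_m$, we may assume that it is zero. Apply Proposition 4, with $f_k=1$ for the indices $k<m$ outside $J$. The integral equals $\int f_m\prod_{k\in J}\varphi_k\,d\mu'$, where $\varphi_k$ is $\Phi'_{D\cup\{k,m\}}$-measurable. This vanishes by satedness. ∎

The next lemma removes the requirement that the distinguished coordinate be the largest.

**Lemma 7.** Let $D\subseteq V$, $i\in V$ and $J\subseteq V\setminus\{i\}$. Let $f\in L^\infty(\Phi_{D\cup\{i\}})$, and let $f_k\in L^\infty(\Phi_{D\cup\{k\}})$ for $k\in J$. If
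$$\int f(x_i)\prod_{k\in J}f_k(x_k)\,d\lambda\ne0,$$
then there are $\varphi_k\in L^\infty(\Phi_{D\cup\{i,k\}})$ with $\int f\prod_{k\in J}\varphi_k\,d\mu\ne0$.

*Proof.* We use induction on $|J|$. Recall that products of bounded functions, one from each of finitely many $\sigma$-algebras, span a dense subspace of $L^2$ of their join. If every element of $J$ is less than $i$, this fact and Lemma 6 give the result.

Otherwise let $m=\max J>i$ and $J'=J\setminus\{m\}$. By Lemma 6 and density, the integral remains nonzero when $f_m$ is replaced by a suitable product $\prod_{k\in J'\cup\{i\}}\psi_k$ with $\psi_k\in L^\infty(\Phi_{D\cup\{k,m\}})$. Since $\psi_k(x_m)=\psi_k(x_k)$,
$$\int (f\psi_i)(x_i)\prod_{k\in J'}(f_k\psi_k)(x_k)\,d\lambda\ne0 .$$
The induction hypothesis, applied to these functions, supplies $\varphi_k$ for $k\in J'$. Take $\varphi_m=\psi_i$. ∎

For $\emptyset\ne e\subsetneq V$, put $\Psi_e=\bigvee_{k\notin e}\Phi_{e\cup\{k\}}$.

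**Proposition 8.** If $i\in e$ and $f\in L^\infty(\Phi_e)$, then
$$
\mathbb E_\lambda\big(f(x_i)\mid (x_k)_{k\notin e}\big)=\mathbb E_\mu(f\mid\Psi_e)(x_i).
$$

*Proof.* The right side agrees almost surely with a function of $(x_k)_{k\notin e}$. So we may assume that $\mathbb E_\mu(f\mid\Psi_e)=0$, and we must show that the left side vanishes.

If it does not, then $\int f(x_i)\prod_{k\notin e}f_k(x_k)\,d\lambda\ne0$ for some bounded $f_k$. Write $e=\{i_1,\dots,i_n\}$, and recall that $f(x_i)=f(x_{i_p})$ for every $p$.

Suppose each $f_k$ is $\Phi_{\{i_1,\dots,i_{p-1},k\}}$-measurable, as is automatic for $p=1$. Apply Lemma 7 with $D=\{i_1,\dots,i_{p-1}\}$, $J=V\setminus e$ and distinguished coordinate $i_p$. It gives $\Phi_{\{i_1,\dots,i_p,k\}}$-measurable functions $\varphi_k$ with
$$
\int f(x_i)\prod_{k\notin e}\varphi_k(x_k)\,d\lambda=\int f\prod_{k\notin e}\varphi_k\,d\mu\ne0 .
$$
Replace $f_k$ by $\varphi_k$ and continue. At $p=n$ the product $\prod_k\varphi_k$ is $\Psi_e$-measurable, which contradicts $\mathbb E_\mu(f\mid\Psi_e)=0$. ∎

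## 6. Removal

The following is a version of the infinitary removal lemma of [Tao, A1]. We include a short proof that removes one $\sigma$-algebra at a time.

**Proposition 9.** For every line law and all Borel sets $A_0,\dots,A_d\subseteq\Omega$,
$$\lambda(A_0\times\dots\times A_d)=0\quad\Longrightarrow\quad\mu(A_0\cap\dots\cap A_d)=0 .$$

*Proof.* By Lemma 5 we may assume that $\lambda$ is sated. Let $\mathcal U$ be a nonempty family of nonempty subsets of $V$ that is closed under taking supersets. Put
$$\mathcal F_i(\mathcal U)=\bigvee_{e\in\mathcal U,\ i\in e}\Phi_e .$$
We prove the implication for sets $A_i\in\mathcal F_i(\mathcal U)$ by induction on $|\mathcal U|$. For $\mathcal U=\{V\}$, the two measures in the statement are equal. When $\mathcal U$ consists of all nonempty subsets, we obtain the proposition.

Let $e\ne V$ be a minimal member of $\mathcal U$, and put $\mathcal H_i=\mathcal F_i(\mathcal U\setminus\{e\})$. For $i\notin e$ we have $\mathcal F_i(\mathcal U)=\mathcal H_i$. For $i\in e$ we have $\mathcal F_i(\mathcal U)=\mathcal H_i\vee\Phi_e$ and $\Psi_e\subseteq\mathcal H_i$.

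Let $\mathcal G=\mathcal H_0\otimes\dots\otimes\mathcal H_d$. Every member of $\mathcal U\setminus\{e\}$ contains an element outside $e$. So, up to $\lambda$-null sets, $\mathcal G$ is contained in the $\sigma$-algebra generated by $(x_k)_{k\notin e}$. For $i\in e$, $\varphi\in L^\infty(\Phi_e)$ and $\psi\in L^\infty(\mathcal H_i)$, Proposition 8 therefore gives
$$
\mathbb E_\lambda\big((\varphi\psi)(x_i)\mid\mathcal G\big)=\big(\psi\,\mathbb E_\mu(\varphi\mid\Psi_e)\big)(x_i). \tag{10}
$$
The right side is an $\mathcal H_i$-measurable function of $x_i$. By density,
$$
\mathbb E_\lambda\big(f(x_i)\mid\mathcal G\big)=\mathbb E_\mu(f\mid\mathcal H_i)(x_i)
\qquad\big(i\in e,\ f\in L^2(\mathcal H_i\vee\Phi_e)\big). \tag{11}
$$

Now suppose that $A_i\in\mathcal F_i(\mathcal U)$ and $\lambda(\prod_iA_i)=0$. For $C\in\Phi_e$, put $p_C=\mathbb E_\mu(1_C\mid\Psi_e)$. By (10) and (11), $p_C=\mathbb E_\mu(1_C\mid\mathcal H_i)$ for every $i\in e$. Define sets $A_i^C\in\mathcal H_i$ by
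$$
A_i^C=\Big\{\mathbb E_\mu(1_{C\setminus A_i}\mid\mathcal H_i)<\frac{p_C}{d+1}\Big\}\quad(i\in e),
\qquad A_i^C=A_i\quad(i\notin e).
$$

Fix $i_0\in e$. Neither $1_C(x_i)$ nor $p_C(x_i)$ depends on the choice of $i\in e$. In particular,
$$\prod_{i\in e}1_{A_i}(x_i)\ \ge\ 1_C(x_{i_0})-\sum_{i\in e}1_{C\setminus A_i}(x_i).$$
By (11), the conditional expectation of the right side given $\mathcal G$ is strictly positive on the $\mathcal G$-measurable set $\prod_iA_i^C$. The integral of the left side over this set is at most $\lambda(\prod_iA_i)=0$. Hence $\lambda(\prod_iA_i^C)=0$, and the induction hypothesis gives
$$\mu\Big(\bigcap_iA_i^C\Big)=0\qquad\text{for every } C\in\Phi_e. \tag{12}$$

Choose a refining sequence of finite $\Phi_e$-measurable partitions $\mathcal P_n$ that generates $\Phi_e$ up to null sets. For $i\in e$ and $C\in\mathcal P_n$, almost everywhere on $C$ we have $p_C>0$ and
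$$
\mathbb E_\mu(1_{\Omega\setminus A_i}\mid\mathcal H_i\vee\mathcal P_n)=\frac{\mathbb E_\mu(1_{C\setminus A_i}\mid\mathcal H_i)}{p_C}.
$$
By martingale convergence, the left side tends to $0$ almost everywhere on $A_i$. So almost every point of $\bigcap_iA_i$ lies in $\bigcap_iA_i^C$ for some cell $C$ of some $\mathcal P_n$. There are only countably many cells, so (12) gives $\mu(\bigcap_iA_i)=0$. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** Suppose the theorem fails for some $d$ and $\delta$. Then for every $r$ there are a triangular family with $r$ letters and a set $A$ of measure at least $\delta$ for which all the intersections in the theorem have measure less than $1/r$.

Put $T_{k,h}=\mathrm{id}$ for $h>r$. This gives an action of $\Gamma(\mathbb N)$ and a $\{0,1\}$-valued process $u_r(\gamma)=1_A(\gamma x)$. Finite additivity is enough to define the finite-dimensional distributions of $u_r$, and hence its law.

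A weak subsequential limit $u$ of these processes satisfies $\mathbb P(u(1)=1)\ge\delta$ and
$$\mathbb P\big(u(s_k^\alpha)=1\text{ for all }k\in V\big)=0\qquad\text{for every nonempty finite }\alpha\subset\mathbb N .$$
Lemma 2 then gives a line law on $\{0,1\}$ with $\mu(\{1\})\ge\delta$ and $\lambda(\{1\}^V)=0$. This contradicts Proposition 9. ∎

**Proof of Theorem A.** Given $g_1,\dots,g_r\in G$, the family $T_{k,h}=T_k^{g_h}$ is triangular. By Theorem B, $R=R_c(A)$ is $\mathrm{IP}_r^*$.

Suppose that $FR\ne G$ whenever $|F|\le2^{r-1}$. Choose $g_1,\dots,g_r$ recursively as follows. Let $F_n$ be the set of increasing products of $g_1,\dots,g_{n-1}$, including the empty product. Since $|F_n|\le2^{r-1}$, we can choose $g_n\notin F_n^{-1}R$. Then no nonempty increasing product of $g_1,\dots,g_r$ lies in $R$, which is a contradiction.

For right translates, use decreasing products, choose $g_n\notin RF_n^{-1}$, and reverse the resulting sequence. ∎

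**Proof of Corollary C.** Apply Theorem B to the finitely additive measure $\mathfrak m$, with $T_{k,h}$ multiplying the $k$th coordinate of $G^d$ on the left by $g_h$. ∎

**Recovering the classical theorems.** For pairwise commuting invertible transformations $U_{k,h}$, take $T_{k,h}=U_{k,h}U_{k-1,h}^{-1}$, where $U_{0,h}=\mathrm{id}$. Theorem B then gives the IP Szemerédi theorem [FK2].

For the density Hales–Jewett theorem [FK3], take a uniformly random word in $V^n$ and place a wildcard at a uniformly random position. The $k$th point of the resulting combinatorial line has density $(d+1)N_k/n$ with respect to the uniform measure, where $N_k$ counts occurrences of $k$. This density tends to $1$ in $L^1$ as $n\to\infty$. So there are exactly uniform random variables $y_0,\dots,y_d:[0,1]\to V^n$ that form a combinatorial line, in this order, with probability $1-o(1)$.

Choose invertible measure-preserving maps $\sigma_k$ of $[0,1]$ with $y_0\circ\sigma_k=y_k$ and $\sigma_0=\mathrm{id}$. Let $T_{k,h}$ act on the $h$th coordinate of $[0,1]^r$ by $\sigma_k\sigma_{k-1}^{-1}$. This family is triangular. Let $\pi:[0,1]^r\to V^{nr}$ apply $y_0$ in each coordinate.

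For $x$ outside a set of measure $o(1)$, the points $\pi(T_{k,\alpha}\cdots T_{1,\alpha}x)$, $0\le k\le d$, form a combinatorial line for every nonempty $\alpha$. Once this exceptional set has measure less than $c$, Theorem B applied to $\pi^{-1}E$ shows that every $E\subseteq V^{nr}$ of density at least $\delta$ contains a combinatorial line. Larger dimensions follow by restricting to a slice of density at least $\delta$.
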